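\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\parskip \medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\bP{\mathbb{P}}
\def\bE{\mathbb{E}}
\def\cT{\mathcal{T}}
\def\cR{\mathcal{R}}
\def\cI{\mathcal{I}}
\def\cV{\mathcal{V}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\bt{\mathbf{t}}
\newcommand{\BCap}{\mathrm{BCap}}
\renewcommand{\epsilon}{\varepsilon}
\allowdisplaybreaks

\begin{document}

\title{\bf The volume of the branching random walk sausage\\ in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We obtain a complete asymptotic expansion for the number of sites visited by a critical branching random walk on $\Z^4$ conditioned to have $n$ particles, and more generally for the volume of the Minkowski sum of its range with a finite set $A$. The expansion holds in every $L^p$. Its $k$-th term is of order $n/(\log n)^k$, and is proportional to a renormalised $k$-fold self-intersection local time of the integrated super-Brownian excursion, which we construct. In particular, the fluctuations of the range are of order $n/(\log n)^2$ and are not Gaussian. The set $A$ enters only through one number, a four-dimensional {\it branching capacity}, which also governs the probability of hitting $A$ to all orders.
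\newline
\newline
\emph{Keywords and phrases.} Branching random walk, range, Wiener sausage, branching capacity, self-intersection local time, critical dimension.
\newline
MSC 2020 \emph{subject classifications.} 60J80; 60F05; 60J55; 60J45.
\end{abstract}

\section{Introduction}

This paper is about the number of sites visited by a critical branching random walk on $\Z^4$ with $n$ particles. Dimension four is critical for this quantity, as dimension two is for an ordinary random walk: the number of sites is of order $n/\log n$. To our knowledge, nothing was known beyond this first order. We determine all the subsequent terms, both for the range and for the {\it sausage} obtained by adding a finite set to it. Two objects are needed to state the result, and we construct both: a branching capacity in dimension four, and the renormalised self-intersection local times of all orders of the scaling limit.

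\paragraph{The model.}
Let $\mu$ be an offspring distribution with mean one, variance $\sigma^2>0$, and a finite exponential moment. Let $\cT$ be a Bienaym\'e-Galton-Watson tree with offspring distribution $\mu$. The edges of $\cT$ carry independent increments, uniform on the eight unit vectors of $\Z^4$. Under $\bP_x$ the root sits at $x$, and the position $X_v$ of a vertex $v$ is $x$ plus the sum of the increments between the root and $v$. The range is $\cR=\{X_v:v\in\cT\}$, and for a finite nonempty set $A\subset\Z^4$, the sausage is $\cR+A=\{x+a:x\in\cR,\ a\in A\}$.

We write $\bP=\bP_0$ and $\bP^{(n)}=\bP(\,\cdot\mid |\cT|=n)$, where $n\ge2$ always denotes an integer with $\bP(|\cT|=n)>0$. Under $\bP^{(n)}$ the spatial scale of the walk is
\[
\lambda=\lambda_n=\Big(\frac{n}{4\sigma^2}\Big)^{1/4}.
\]
The scaling limit is the integrated super-Brownian excursion (ISE) of Aldous~\cite{Ald93b}. Let $e$ be a standard Brownian excursion of duration one. Given $e$, let $(W_t)_{t\in[0,1]}$ be the continuous centred Gaussian process in $\R^4$ whose coordinates are independent, each with covariance $\min_{[s,t]}e$. Then ISE is the random probability measure $\cI=\int_0^1\delta_{W_t}\,dt$.

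\paragraph{Wiener sausages.}
For ordinary walks in the critical dimension two, the picture is classical. Spitzer~\cite{Sp64} found that the logarithmic capacity of $A$ appears at second order in the mean area of the Wiener sausage. Le Gall proved that the fluctuations of the range are non-Gaussian~\cite{LG86}, and then expanded the area of the Wiener sausage to all orders~\cite{LG90}, in terms of the renormalised self-intersection local times of Dynkin~\cite{Dyn88a}. Bass and Rosen~\cite{BR05} proved such an expansion for the range of a planar random walk, coupled with a Brownian motion.

For branching random walks, the first order is understood in all dimensions, following Le Gall and Lin~\cite{LGL15,LGL16}. When $d\ge5$, Asselah, Okada, Schapira and Sousi~\cite{AOSS25} showed that the sausage built on the infinite invariant tree grows linearly, at a rate equal to the branching capacity of $A$ defined by Zhu~\cite{Zhu16}. In dimension four, under $\bP^{(n)}$,
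\begin{equation}\label{first.order}
\frac{\log n}{n}\,|\cR|\ \longrightarrow\ \frac{\pi^2}{\sigma^2}\qquad\text{in probability}.
\end{equation}
This is due to Le Gall and Lin~\cite{LGL16} for geometric $\mu$, and to Zhu~\cite{Zhu21} in general; see Delmas~\cite{Del99} for a continuous counterpart. Bai and Hu~\cite{BH25} ask for the fluctuations of $|\cR|$ when $d\ge4$, and prove a central limit theorem when $d>16$ for a stationary variant of the range, with geometric $\mu$. Finally, it is suggested in~\cite{AOSS25}, for the related problem of the capacity of an ordinary sausage in $\Z^4$, that $A$ should be felt only at second order, through a suitable notion of branching capacity.

\paragraph{Hitting probabilities.}
Zhu~\cite[Theorem 1.1]{Zhu21} proved that for every finite nonempty $A\subset\Z^4$,
\begin{equation}\label{zhu}
\lim_{|x|\to\infty}|x|^2\log|x|\cdot\bP_x(\cR\cap A\neq\emptyset)=\frac1{2\sigma^2}.
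\end{equation}
The limit does not depend on $A$, so a capacity has to be sought in the corrections. For $r>0$, let $\zeta(r)$ be the unique positive solution of
\begin{equation}\label{def.zeta}
\frac1{\zeta}+\log\frac1{\zeta}=\log r .
\end{equation}
Thus $1/\zeta(r)=\log r-\log\log r+o(1)$ as $r\to\infty$.

\begin{theorem}\label{thm.hit}
There are absolute constants $a_3,a_4,\dots$ such that the following holds. For every finite nonempty $A\subset\Z^4$, there is a unique number $\BCap(A)>0$ such that for every $K\ge2$, as $|x|\to\infty$,
\begin{equation}\label{hit.exp}
\bP_x(\cR\cap A\neq\emptyset)=\frac1{2\sigma^2|x|^2}\Big(z+\sum_{k=3}^Ka_kz^k+O(z^{K+1})\Big),\qquad z=\zeta\Big(\frac{|x|}{\BCap(A)}\Big).
\end{equation}
The set function $\BCap$ is translation invariant and nondecreasing. Moreover, $\BCap(A)<\BCap(B)$ if $A\subset B$ and some point of $B\setminus A$ is joined to infinity by a path avoiding $A$.
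\end{theorem}

We call $\BCap(A)$ the branching capacity of $A$. It depends on $\mu$, and it enters \eqref{hit.exp} as a length, like the logarithmic capacity in the plane. For branching Brownian motion hitting a ball, where the problem reduces to an ordinary differential equation, an expansion to all orders was obtained by Berestycki, Hutchcroft and Jego~\cite{BHJ23}, who also show that it diverges.

\paragraph{Self-intersection local times.}
Fix a smooth, radial, nonnegative function $\psi$ on $\R^4$, supported in the unit ball and with integral one. Let $\psi_\epsilon(x)=\epsilon^{-4}\psi(x/\epsilon)$, and for $m\ge1$ set
\[
\alpha_m(\epsilon)=\int_{\R^4}(\cI*\psi_\epsilon)(y)^m\,dy .
\]
This is a mollified $m$-fold self-intersection local time. In Section~\ref{sec.silt} we define by an explicit recursion polynomials $p_{k,m}$ of degree at most $k-m$, which depend only on $\psi$, and we set
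\begin{equation}\label{def.gammaeps}
\gamma_k(\epsilon)=\alpha_k(\epsilon)+\sum_{m=1}^{k-1}p_{k,m}(\log\epsilon)\,\alpha_m(\epsilon).
\end{equation}
For instance $\gamma_1(\epsilon)=1$, and $\gamma_2(\epsilon)=\alpha_2(\epsilon)-\frac2{\pi^2}\log\frac1\epsilon$ up to an additive constant.

\begin{proposition}\label{prop.silt}
For each $k\ge1$ there is a random variable $\gamma_k$, which does not depend on $\psi$, such that for every $p\ge1$ and some $c=c(k,p)>0$,
\[
\|\gamma_k(\epsilon)-\gamma_k\|_p=O(\epsilon^c)\qquad\text{as }\epsilon\to0 .
\]
Furthermore, $\bE[\exp(t|\gamma_2|)]=\infty$ for $t$ large enough. In particular, $\gamma_2$ is neither constant nor Gaussian.
\end{proposition}

Self-intersection local times of superprocesses go back to Dynkin~\cite{Dyn88b}, and the renormalisation of the double one to Rosen~\cite{Ros92}. We are not aware of an earlier construction of $\gamma_k$ for $k\ge3$.

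\paragraph{Volume of the sausage.}
Our main result is the branching analogue of the expansions of Le Gall and of Bass and Rosen.

\begin{theorem}\label{thm.main}
For every $n$, the branching random walk with law $\bP^{(n)}$ and the measure $\cI$ can be coupled in such a way that the following holds. For every finite nonempty $A\subset\Z^4$ and all $K,p\ge1$, there is a constant $C=C(\mu,A,K,p)$ such that
\begin{equation}\label{main.exp}
\Bigg\|\,|\cR+A|-\frac{\pi^2n}{4\sigma^2}\sum_{k=1}^K\frac{(-\pi^2)^{k-1}}{k!}\,\gamma_k\,z_n^k\,\Bigg\|_p\le\frac{Cn}{(\log n)^{K+1}},\qquad z_n=\zeta\Big(\frac{\lambda_n}{\BCap(A)}\Big).
\end{equation}
\end{theorem}

Since $z_n\sim4/\log n$, the case $K=1$ contains \eqref{first.order}. The theorem also gives all moments of $|\cR+A|$ to all orders in $1/\log n$. The case $K=2$ already answers the question of Bai and Hu in the critical dimension, and shows how the branching capacity is read off from the sausage.

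\begin{corollary}\label{cor.main}
Let $A,B\subset\Z^4$ be finite and nonempty. Under $\bP^{(n)}$, as $n\to\infty$,
\begin{equation}\label{cor.fluct}
\frac{(\log n)^2}{n}\Big(|\cR+A|-\bE^{(n)}|\cR+A|\Big)\ \longrightarrow\ -\frac{2\pi^4}{\sigma^2}\big(\gamma_2-\bE\gamma_2\big)
\end{equation}
in law, with convergence of all moments. With $b=\log(\sigma^2/64)-2\pi^2\bE\gamma_2$, one has
\begin{equation}\label{cor.mean}
\bE^{(n)}|\cR+A|=\frac{\pi^2n}{\sigma^2}\Big(\frac1{\log n}+\frac{4\log\log n+4\log\BCap(A)+b+o(1)}{(\log n)^2}\Big).
\end{equation}
Finally, in every $L^p$,
\begin{equation}\label{cor.ksw}
\frac{(\log n)^2}{n}\Big(|\cR+B|-|\cR+A|\Big)\ \longrightarrow\ \frac{4\pi^2}{\sigma^2}\log\frac{\BCap(B)}{\BCap(A)} .
\end{equation}
\end{corollary}

Taking $A=\{0\}$, and for $B$ the origin together with its neighbours, \eqref{cor.ksw} is a law of large numbers for the outer boundary of the range. Its limit is positive by Theorem~\ref{thm.hit}.

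The proof of Theorem~\ref{thm.main} rests on a comparison principle, Proposition~\ref{prop.comp}. It says that two small obstacles, hard or soft, produce almost the same volume as soon as they have almost the same hitting probabilities on one sphere surrounding them. We use it to replace $A$ by a weak smooth potential of radius $\lambda/(\log n)^\beta$, with $\beta$ large. The corresponding volume is an explicit functional of the occupation measure, and \eqref{main.exp} is its Taylor expansion. Comparing two smooth potentials with each other proves the existence of $\gamma_k$, so that no cancellation between diverging terms has to be computed. Two of these ideas come from physics. The replacement of a hard core by a soft potential goes back to Dyson~\cite{Dys57}, and \eqref{def.zeta} is a two-loop running coupling in the sense of the renormalisation group.

\noindent\textbf{Notation.}
We write $f\lesssim h$, or $f=O(h)$, if $|f|\le Ch$, and $f\asymp h$ if the bound holds in both directions. The constant $C$ may depend on $\mu$, on $\psi$, and on parameters declared to be fixed. The Euclidean norm is $|\cdot|$, and $B(r)$ is the closed ball of radius $r$ centred at the origin. The transition operator of simple random walk is $P$, and its Green's function is $g$. We recall from~\cite[Theorem 4.3.1]{LL10} that
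\begin{equation}\label{green}
g(x)=\frac{2}{\pi^2|x|^2}+O(|x|^{-4}).
\end{equation}
We also use the following standard bounds, where $H$ is the height of $\cT$; see~\cite[Chapter 6]{Pit06} and~\cite{ADJ13}:
\begin{equation}\label{tree.facts}
\bP(|\cT|=n)\asymp n^{-3/2},\qquad\bP(|\cT|>k)\lesssim k^{-1/2},\qquad\bE^{(n)}[H^2]\lesssim n .
\end{equation}

Section~\ref{sec.comp} contains the comparison principle. In Section~\ref{sec.hit} we prove Theorem~\ref{thm.hit}, and we build soft obstacles with prescribed hitting probabilities. The coupling is constructed in Section~\ref{sec.coupling}. Proposition~\ref{prop.silt} is proved in Section~\ref{sec.silt}, and Theorem~\ref{thm.main} with its corollary in Section~\ref{sec.main}. Section~\ref{sec.open} lists some open problems.

\section{Obstacles \& a comparison principle}\label{sec.comp}

In this section we show that the volume associated with an obstacle is essentially determined by its hitting probabilities from far away. The estimate is first proved for a tree of random size, and then transferred to $\bP^{(n)}$.

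\subsection{Obstacles}

For a function $\kappa:\Z^4\to[0,1]$, let
\[
u_\kappa(x)=1-\bE_x\Big[\prod_{v\in\cT}\big(1-\kappa(X_v)\big)\Big].
\]
When $\kappa=\mathbf 1_A$ this is $\bP_x(\cR\cap A\ne\emptyset)$, and we denote it by $u_A(x)$. Conditioning on the first generation gives
\begin{equation}\label{eq.u}
u_\kappa=\kappa+(1-\kappa)F(Pu_\kappa),\qquad\text{where}\quad F(p)=1-\sum_{i\ge0}\mu(i)(1-p)^i .
\end{equation}
On $[0,1]$ the function $F$ is concave, nondecreasing and $1$-Lipschitz. It satisfies $F'(p)\ge1-\sigma^2p$ and $F(p)=p-\frac{\sigma^2}2p^2+O(p^3)$. Writing $\kappa\oplus\kappa'=1-(1-\kappa)(1-\kappa')$, union bounds give
\begin{equation}\label{union}
u_\kappa\le g*\kappa,\qquad u_\kappa\le u_{\kappa\oplus\kappa'}\le u_\kappa+u_{\kappa'} .
\end{equation}

An {\it obstacle} is a finitely supported function $j:\Z^4\to[0,1]$. By a {\it spatial tree} we mean a finite plane tree $\bt$ with positions $(X_v)_{v\in\bt}$. We define its volume with respect to $j$ by
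\[
V_j(\bt)=\sum_{y\in\Z^4}\Big(1-\prod_{v\in\bt}\big(1-j(y-X_v)\big)\Big),
\]
and we write $V_j=V_j(\cT)$. Thus $V_{\mathbf 1_A}=|\cR+A|$. Adding a vertex to $\bt$ increases $V_j(\bt)$ by at most $\|j\|_1$. Let $\partial_\rho=\{x\in\Z^4:\rho<|x|\le\rho+1\}$.

\begin{proposition}\label{prop.comp}
Fix $M\ge1$. Let $2\le\rho\le\lambda_n$ and $\delta\ge0$. Let $j$ and $j'$ be obstacles supported in $B(\rho)$, such that $\|j\|_1,\|j'\|_1\le M$ and
\[
|u_j(x)-u_{j'}(x)|\le\delta\rho^{-2}\qquad\text{for all }x\in\partial_\rho .
\]
Then, with a constant depending only on $M$ and $\mu$,
\[
\bE^{(n)}|V_j-V_{j'}|\lesssim n\,\Big(\delta+\frac{\rho^2}{\lambda_n^2}\Big)^{1/7}.
\]
\end{proposition}

\subsection{A second moment estimate}

Under the assumptions of Proposition~\ref{prop.comp}, set $\omega=\delta+\rho^2/\lambda^2$, and for $L\ge1$,
\[
D_y=\prod_{v\in\cT}\big(1-j'(y-X_v)\big)-\prod_{v\in\cT}\big(1-j(y-X_v)\big),\qquad D^L=\sum_{|y|\le L\lambda}D_y .
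\]
Note that $V_j-V_{j'}=\sum_yD_y$.

\begin{lemma}\label{lem.second}
One has $\bE\big[(D^L)^2;\,|\cT|\le2n\big]\lesssim\omega L^6n^{3/2}$.
\end{lemma}

\begin{proof}[\bf Proof]
It is enough to bound $\bE[(D^L)^2(1-1/n)^{|\cT|}]$, which is the sum over $y,y'\in B(L\lambda)$ of
\[
E(y,y')=\bE\big[D_yD_{y'}(1-1/n)^{|\cT|}\big].
\]
Since $|D_{y'}|\le1$, we always have $|E(y,y')|\le u_j(y)+u_{j'}(y)\le g*(j+j')(y)$. The sum of $g*(j+j')$ over a ball of radius $r\ge1$ is $O(r^2)$. Hence the pairs with $|y|\le\rho$ contribute $O(\rho^2L^4\lambda^4)$, and the pairs with $|y-y'|\le4\rho$ contribute $O(\rho^4L^2\lambda^2)$. Both quantities are $O(\omega L^6\lambda^6)$.

Assume now that $|y|>\rho$ and $|y-y'|>4\rho$. The family $(y-X_v)_{v\in\cT}$ is a branching random walk started from $y$. Writing $D_{y'}$ as a difference of two products, we see that $E(y,y')$ is the difference of two terms of the form $h(y)$, where
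\[
h=u_{j\oplus\kappa}-u_{j'\oplus\kappa},\qquad\kappa=\tfrac1n\oplus j''(\cdot+y'-y),\qquad j''\in\{j,j'\}.
\]
By \eqref{union}, both $u_{j\oplus\kappa}-u_j$ and $u_{j'\oplus\kappa}-u_{j'}$ lie between $0$ and $u_\kappa$. By \eqref{tree.facts}, the constant function $1/n$ satisfies $u_{1/n}\lesssim n^{-1/2}$. Using \eqref{union} again, we get for $x\in\partial_\rho$,
\[
|h(x)|\le|u_j(x)-u_{j'}(x)|+u_\kappa(x)\lesssim\delta\rho^{-2}+\lambda^{-2}+|y-y'|^{-2}.
\]
Outside $B(\rho)$, the functions $u_{j\oplus\kappa}$ and $u_{j'\oplus\kappa}$ solve the same equation \eqref{eq.u}. Since $F$ is $1$-Lipschitz, it follows that $|h|\le P|h|$ there. Moreover $|h|\le u_j+u_{j'}$, so $h$ tends to zero at infinity. Simple random walk started from $y$ hits $\partial_\rho$ with probability $O(\rho^2/|y|^2)$, and therefore the maximum principle gives
\[
|h(y)|\lesssim\frac1{|y|^2}\Big(\omega+\frac{\rho^2}{|y-y'|^2}\Big).
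\]
The sum of the right-hand side over the remaining pairs is $O(\omega L^6\lambda^6+\rho^2L^4\lambda^4)$. As $\lambda^6\asymp n^{3/2}$, the lemma follows.
\end{proof}

\subsection{Conditioning on the total size}

The next lemma uses the absolute continuity of the depth-first exploration under $\bP^{(n)}$, a standard device which is also used in~\cite{Zhu21}.

\begin{lemma}\label{lem.transfer}
Let $f$ be a function of spatial trees such that $|f(\bt)|\le|\bt|$, and such that $f$ changes by at most one when a leaf is added. Then for $n^{-1/2}\le\eta\le1/2$,
\[
\bE^{(n)}|f(\cT)|\lesssim\eta n+\eta^{-1}n^{1/4}\,\bE\big[f(\cT)^2;\,|\cT|\le2n\big]^{1/2}.
\]
\end{lemma}

\begin{proof}[\bf Proof]
We may assume that $n$ is large. Let $S$ be a random walk on $\Z$ with steps $\xi-1$, where $\xi$ has law $\mu$. The total size of $s$ independent copies of $\cT$ has the law of the hitting time $\tau_s$ of $-s$ by $S$. By Kemperman's formula, $\bP(\tau_s=m)=\frac sm\bP(S_m=-s)$. If $S_m=-s$, then one of the two halves of the walk has an increment at most $-s/2$. As the steps are bounded below and have finite variance, this has probability at most $e^{-cs^2/m}$. The increment of the other half takes any given value with probability $O(m^{-1/2})$. Hence, for some $c'>0$,
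\begin{equation}\label{kemperman}
\bP(\tau_s=m)\lesssim m^{-1}e^{-c's^2/m}.
\end{equation}

Let $m=\lceil\eta^2n\rceil$. Reveal, in depth-first order, the children of the first $n-m$ vertices, together with their positions. Call this information $\mathfrak h$, and let $s$ be the number of revealed vertices whose own children have not been revealed. For $s\ge1$ we have
\[
\bP^{(n)}(\mathfrak h)=\bP(\mathfrak h)\,\frac{\bP(\tau_s=m)}{\bP(|\cT|=n)}\lesssim\eta^{-2}\sqrt n\,e^{-c's^2/m}\,\bP(\mathfrak h).
\]
Say that $\mathfrak h$ is good if $s^2\le\eta n$. Summing the last bound over the other values of $\mathfrak h$, whose total $\bP$-probability is at most $\bP(|\cT|>n-m)\lesssim n^{-1/2}$, gives
\[
\bP^{(n)}(\mathfrak h\text{ is not good})\lesssim\eta^{-2}e^{-c'/(2\eta)}\lesssim\eta .
\]
This event thus contributes $O(\eta n)$ to $\bE^{(n)}|f(\cT)|$.

If $\mathfrak h$ is good, then by the central limit theorem $\bP(\tau_s\le\eta n)\ge\bP(S_{\lfloor\eta n\rfloor}\le-\sqrt{\eta n})\ge c_0>0$. In this case, let $\cT'$ be sampled from $\bP$ conditioned on $\mathfrak h$ and on $|\cT|\le n-m+\eta n$. The spatial trees $\cT$ and $\cT'$ have their first $n-m$ vertices in common, so $|f(\cT)-f(\cT')|\le m+\eta n\lesssim\eta n$. Finally,
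\[
\bE^{(n)}\big[f(\cT')^2;\ \mathfrak h\text{ is good}\big]\lesssim\eta^{-2}\sqrt n\sum_{\mathfrak h}\frac{\bP(\mathfrak h)}{c_0}\,\bE\big[f(\cT)^2;\,|\cT|\le2n\mid\mathfrak h\big],
\]
and the Cauchy-Schwarz inequality completes the proof.
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{prop.comp}]
Since $|V_j-V_{j'}|\le Mn$, we may assume that $\omega$ is small. Let $L=\omega^{-1/14}$ and $\eta=\omega^{1/7}$. Then $L\ge2$ and $n^{-1/2}\le\eta\le1/2$. Lemma~\ref{lem.transfer} applied to $D^L/(2M)$, together with Lemma~\ref{lem.second}, gives
\[
\bE^{(n)}|D^L|\lesssim n\big(\eta+\eta^{-1}L^3\omega^{1/2}\big)\lesssim n\omega^{1/7}.
\]
On the other hand, $|V_j-V_{j'}-D^L|$ is at most $2M$ times the number of vertices $v$ with $|X_v|>(L-1)\lambda$. Given the tree, the mean of $|X_v|^2$ is at most $H$. By Markov's inequality and \eqref{tree.facts}, the expected number of such vertices is $O(n/L^2)=O(n\omega^{1/7})$.
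\end{proof}

\section{Hitting probabilities and branching capacity}\label{sec.hit}

Our aim here is to compute $u_j$ far from the obstacle, first when $j=\mathbf 1_A$, and then when $j$ is weak and smooth. On large scales $I-P$ acts as $-\Delta/8$. By \eqref{eq.u}, the function $2\sigma^2u_j$ should therefore be close to a solution of $-\Delta\Phi+2\Phi^2=0$ outside the obstacle.

\subsection{Approximate radial solutions}

Differentiating \eqref{def.zeta} gives $r\zeta'(r)=-\zeta^2/(1+\zeta)$. Let $\cD$ be the operator $\frac{z^2}{1+z}\frac{d}{dz}$. If $\Phi(x)=|x|^{-2}w(\log|x|)$, then $\Delta\Phi=|x|^{-4}(w''-2w')$. Hence for $R>0$ and a polynomial $f$, the function $\Phi(x)=|x|^{-2}f(\zeta(|x|/R))$ satisfies
\begin{equation}\label{radial}
-\Delta\Phi+2\Phi^2=|x|^{-4}\,\cE(f)\big(\zeta(|x|/R)\big),\qquad\text{where}\quad\cE(f)=2f^2-2\cD f-\cD^2f .
\end{equation}
For $f(z)=z$ one finds $\cE(f)=3z^4+O(z^5)$. If $f=z+O(z^3)$ and $k\ge3$, then adding $az^k$ to $f$ changes $\cE(f)$ by $(4-2k)az^{k+1}+O(z^{k+2})$. There is thus a unique sequence $a_3=3/2,a_4,\dots$ such that for all $K\ge2$,
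\begin{equation}\label{def.fK}
f_K(z)=z+\sum_{k=3}^Ka_kz^k\qquad\text{satisfies}\qquad\cE(f_K)=O(z^{K+2}).
\end{equation}
We set
\[
U_{K,R}(x)=|x|^{-2}f_K\big(\zeta(|x|/R)\big)\quad\text{for }x\neq0,\qquad U_{K,R}(0)=0 .
\]
With this notation, \eqref{hit.exp} says that $2\sigma^2u_A(x)=U_{K,R}(x)+O(|x|^{-2}(\log|x|)^{-K-1})$ for $R=\BCap(A)$.

\subsection{Proof of Theorem~\ref{thm.hit}}

In this subsection $A$ is fixed, $t$ stands for $\log|x|$, and all estimates are for large $|x|$. For $y\in\R^4$, let $[y]$ be a nearest lattice point.

\begin{lemma}\label{lem.potential}
Let $b>1$. Let $h:\Z^4\to\R$ be such that $h(x)=o(|x|^{-2})$, and such that $q=(I-P)h$ satisfies $q(x)=O(|x|^{-4}t^{-b})$. Then there is an absolutely continuous function $v$ such that
\[
|x|^2h(x)=v(t)+O(t^{-b}),
\]
and such that for almost every $t$, $v'(t)$ is the average of $4|y|^4q([y])$ over the sphere $\{y\in\R^4:|y|=e^t\}$.
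\end{lemma}

\begin{proof}[\bf Proof]
The function $q$ is summable, and $h=g*q$ by the maximum principle. By \eqref{green},
\[
\sum_{|y|\le|x|/2}|q(y)|\,\Big|g(x-y)-\frac2{\pi^2|x|^2}\Big|\lesssim\frac1{|x|^3}\sum_{|y|\le|x|/2}(1+|y|)\,|q(y)|\lesssim\frac{t^{-b}}{|x|^2},
\]
and also $\sum_{|y|>|x|/2}|q(y)|g(x-y)\lesssim|x|^{-2}t^{-b}$. Therefore
\[
|x|^2h(x)=\frac2{\pi^2}\sum_{|y|\le|x|/2}q(y)+O(t^{-b}).
\]
Letting $|x|\to\infty$ shows that $\sum_yq(y)=0$. The sum of $|q(y)|$ over $|x|/2<|y|\le2|x|$ is $O(t^{-b})$, so we can take
\[
v(t)=-\frac2{\pi^2}\int_{|y|>e^t}q([y])\,dy .
\]
The formula for $v'$ holds because the unit sphere has area $2\pi^2$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm.hit}]
Let $u=2\sigma^2u_A$. By \eqref{zhu} we have $|x|^2u(x)\sim1/t$, and \eqref{eq.u} gives
\begin{equation}\label{eq.ubar}
(I-P)u=-\tfrac14u^2+O(|x|^{-6}).
\end{equation}
Apply Lemma~\ref{lem.potential} to $u$, with $b=2$. We get $|x|^2u(x)=v(t)+O(t^{-2})$, where $v(t)\sim1/t$ and $v'=-(v+O(t^{-2}))^2$. Thus $(1/v)'=1+O(1/t)$, and
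\begin{equation}\label{u.first}
|x|^2u(x)=\frac1t+O\Big(\frac{\log t}{t^2}\Big).
\end{equation}

Now fix $K\ge2$ and $R>0$, and let $U=U_{K,R}$ and $h=u-U$. The estimate \eqref{u.first} also holds for $U$, and in particular $|x|^2h=O(t^{-3/2})$. By Taylor's formula, \eqref{radial} and \eqref{def.fK}, we have $(I-P)U=-\frac14U^2+O(|x|^{-4}t^{-K-2})$. Subtracting this from \eqref{eq.ubar} yields
\[
4|x|^4(I-P)h=-\Big(\frac2t+O\Big(\frac{\log t}{t^2}\Big)\Big)|x|^2h+O(t^{-K-2}).
\]
Suppose that $|x|^2h=O(t^{-m})$ for some $m\in[3/2,K]$. Then Lemma~\ref{lem.potential} applies to $h$, with $b=m+1$. It provides a new function $v$, with $|x|^2h=v(t)+O(t^{-m-1})$ and
\[
v'=-\frac{2v}t+O(t^{-m-2}\log t),\qquad\text{that is,}\qquad(t^2v)'=O(t^{-m}\log t).
\]
So $t^2v(t)$ converges to a limit $\ell$, and
\begin{equation}\label{improve}
|x|^2h(x)=\ell\,t^{-2}+O(t^{-m-1}\log t).
\end{equation}
We first use this with $m=3/2$. Since $f_K(z)=z+O(z^3)$ and
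\begin{equation}\label{change.R}
\zeta(|x|/R)=\zeta(|x|)+t^{-2}\log R+O(t^{-3}\log t),
\end{equation}
the limit $\ell$ does not depend on $K$, and it vanishes for exactly one value of $R$. We define $\BCap(A)$ to be this value. For this choice of $R$, applying \eqref{improve} repeatedly raises the exponent $m$ by $1/2$ at each step, until $|x|^2h=O(t^{-K})$. As $K$ is arbitrary and $f_{K+1}-f_K=O(z^{K+1})$, this proves \eqref{hit.exp}. Uniqueness, translation invariance and monotonicity all follow from \eqref{hit.exp} and \eqref{change.R}.

It remains to prove the strict inequality. Let $A\subset B$ be as in the statement, and let $h=u_B-u_A$, the probability of hitting $B$ and avoiding $A$. It is positive for all large $x$. Indeed, one line of descent can follow a path from $x$ to $B\setminus A$ avoiding $A$, while all other particles land on this path and have no children. Outside $B$, the concavity of $F$ and \eqref{eq.u} give
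\[
h\ge(1-\sigma^2Pu_B)\,Ph,\qquad\text{with}\quad\sigma^2Pu_B(x)\sim\frac1{2|x|^2t}.
\]
The function $h_0(x)=|x|^{-2}t^{-3}$ satisfies $Ph_0/h_0-1\sim3/(4|x|^2t)$. Hence $h_0\le(1-\sigma^2Pu_B)Ph_0$ outside a large ball. By the maximum principle, $h\ge ch_0$ outside this ball, for some $c>0$. If the capacities of $A$ and $B$ were equal, \eqref{hit.exp} would give $h=O(|x|^{-2}t^{-4})$, a contradiction.
\end{proof}

\subsection{Soft obstacles}

We now build multiples of $\psi$ whose hitting probabilities mimic $U_{K,R}$. Let $Z(s,\tau)$ be the solution of $\partial_\tau Z=-Z^2/(1+Z)$ with $Z(s,0)=s$, so that
\[
\zeta(re^\tau)=Z(\zeta(r),\tau).
\]
There is $c_1>0$ such that, for real $\tau$, the map $s\mapsto Z(s,\tau)$ is analytic and satisfies $|Z|\le2|s|$ on the complex disc $|s|\le c_1/(1+|\tau|)$. Its expansion is $Z(s,\tau)=s-\tau s^2+\cdots$. By induction, the coefficient of $s^k$ is a polynomial in $\tau$ of degree at most $k-1$.

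For $x\ne0$, let $\Phi_k^{\rm out}(x)$ be the coefficient of $s^k$ in $|x|^{-2}f_K(Z(s,\log|x|))$. It is the same for all $K\ge k$, and $\Phi_1^{\rm out}(x)=|x|^{-2}$. By \eqref{radial} and \eqref{def.fK},
\[
-\Delta\Phi_k^{\rm out}+2\sum_{i=1}^{k-1}\Phi_i^{\rm out}\Phi_{k-i}^{\rm out}=0\qquad\text{on }\R^4\setminus\{0\}.
\]
We construct inductively numbers $\theta_k$ and smooth radial functions $\Phi_k$ on $\R^4$, equal to $\Phi_k^{\rm out}$ on $\{|x|\ge1\}$, such that
\begin{equation}\label{inner}
-\Delta\Phi_k+2\sum_{i=1}^{k-1}\Phi_i\Phi_{k-i}=4\pi^2\theta_k\psi .
\end{equation}
Start from any smooth radial function $\widetilde\Phi_k$ which equals $\Phi_k^{\rm out}$ on $\{|x|\ge1\}$, and denote by $4\pi^2\varphi_k$ the left-hand side of \eqref{inner} with $\widetilde\Phi_k$ in place of $\Phi_k$. The function $\varphi_k$ is smooth, radial and supported in the unit ball. Let
\[
\theta_k=\int\varphi_k,\qquad\Phi_k=\widetilde\Phi_k+|\cdot|^{-2}*(\theta_k\psi-\varphi_k).
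\]
Then \eqref{inner} holds because $-\Delta|x|^{-2}=4\pi^2\delta_0$, and the added term vanishes on $\{|x|\ge1\}$ by Newton's theorem. Note that $\theta_1=1$ and $\Phi_1=|\cdot|^{-2}*\psi>0$.

Let $\Theta_K(s)=\sum_{k=1}^K\theta_ks^k$. For $\rho\ge1$ and $R>0$, define
\begin{equation}\label{def.soft}
j_{K,\rho,R}(x)=\frac{\pi^2}{4\sigma^2}\,\Theta_K(s)\,\psi_\rho(x),\qquad\text{where}\quad s=\zeta(\rho/R).
\end{equation}

\begin{lemma}\label{lem.soft}
Fix $K\ge2$. There is $s_K>0$ such that if $\rho\ge1$ and $s=\zeta(\rho/R)\le s_K$, then $j=j_{K,\rho,R}$ is an obstacle with $\|j\|_1\lesssim1$, and
\[
|2\sigma^2u_j(x)-U_{K,R}(x)|\lesssim\rho^{-2}\big(s^{K+1}+\rho^{-2}\big)\qquad\text{for }\rho\le|x|\le3\rho .
\]
The constants do not depend on $\rho$ or $R$.
\end{lemma}

\begin{proof}[\bf Proof]
The first assertion is clear, since $\Theta_K(s)\sim s$ as $s\to0$. Let $\chi:\R^4\to[0,1]$ be smooth, equal to one on $B(1)$ and to zero outside $B(2)$. Set
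\[
\Phi(x)=\chi(x)\sum_{k=1}^Ks^k\Phi_k(x)+(1-\chi(x))\,|x|^{-2}f_K\big(Z(s,\log|x|)\big).
\]
On $\{1\le|x|\le2\}$, the two functions being interpolated differ by $O(s^{K+1})$, and so do their derivatives of order at most four. Using \eqref{inner} on $B(2)$, and \eqref{radial} and \eqref{def.fK} outside, we obtain
\[
\big|-\Delta\Phi+2\Phi^2-4\pi^2\Theta_K(s)\psi\big|\lesssim s^{K+1}(1+|x|)^{-4}.
\]
Moreover, for $i\le4$ the derivatives of $\Phi$ of order $i$ are $O(s(1+|x|)^{-2-i})$, and $\Phi\ge0$ if $s$ is small.

Let $\widetilde u(x)=\Phi(x/\rho)/(2\sigma^2\rho^2)$, which takes values in $[0,1]$ if $s$ is small. By Taylor's formula,
\[
\mathrm{res}:=\widetilde u-j-(1-j)F(P\widetilde u)=-\tfrac18\Delta\widetilde u+\tfrac{\sigma^2}2\widetilde u^2-j+O\big((\rho+|x|)^{-6}\big),
\]
and therefore $|\mathrm{res}|\lesssim(s^{K+1}+\rho^{-2})(\rho+|x|)^{-4}$. By \eqref{eq.u}, the function $h=|u_j-\widetilde u|$ satisfies $h\le Ph+|\mathrm{res}|$. It also tends to zero at infinity. Hence
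\[
h\le g*|\mathrm{res}|\lesssim\rho^{-2}\big(s^{K+1}+\rho^{-2}\big).
\]
To conclude, note that $Z(s,\log(|x|/\rho))=\zeta(|x|/R)$, so that $2\sigma^2\widetilde u=U_{K,R}+O(s^{K+1}\rho^{-2})$ on $\{|x|\ge\rho\}$.
\end{proof}

\section{Coupling with ISE}\label{sec.coupling}

This section provides a polynomial rate in the convergence of the occupation measure
\[
\cI_n=\frac1n\sum_{v\in\cT}\delta_{X_v/\lambda}
\]
to ISE. Any power of $n$ will do, so a crude argument suffices. A strong coupling of tree-indexed random walk with tree-indexed Brownian motion is developed in~\cite{BHJ23}. We denote by $\mathcal W_1$ the Wasserstein distance of order one.

\begin{lemma}\label{lem.coupling}
There is $c>0$ such that for every $n$, the branching random walk with law $\bP^{(n)}$ can be coupled with $\cI$ in such a way that $\bE[\mathcal W_1(\cI_n,\cI')]\lesssim n^{-c}$ for some random translate $\cI'$ of $\cI$.
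\end{lemma}

\begin{proof}[\bf Proof]
We couple successively the coding paths, the tree metrics, and the positions of a sample of points.

\noindent{\it Step 1: the paths.}
Let $S$ be the walk from the proof of Lemma~\ref{lem.transfer}, let $h$ be the span of $\mu$, and let $\phi_t$ be the centred Gaussian density on $\R$ with variance $\sigma^2t$. The local limit theorem~\cite[Chapter VII]{Pet75} states that
\begin{equation}\label{llt}
\bP(S_m=x)=h\,\phi_m(x)+O(1/m),\qquad\text{uniformly in }x\in h\Z-m .
\end{equation}
Let $\widetilde\phi_m$ be the density of $S_m$ plus an independent uniform variable on $[0,h)$. Using \eqref{llt} for $|x|\le m^{2/3}$, and Chebyshev's inequality elsewhere, we get $\|\widetilde\phi_m-\phi_m\|_1\lesssim m^{-1/3}$.

Let $S^*$ be $S$ conditioned on $S_n=-1$, and let $b$ be a standard Brownian bridge. Cut $[0,n]$ into $Q=\lfloor n^{1/20}\rfloor$ blocks, with integer lengths $m_i\asymp n/Q$. The increments of $\sigma\sqrt n\,b(\cdot/n)$ over the first $Q-1$ blocks have density
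\[
w(x)\prod_{i<Q}\phi_{m_i}(x_i),\qquad\text{where}\quad w(x)=\frac{\phi_{m_Q}(x_1+\dots+x_{Q-1})}{\phi_n(0)}\lesssim\sqrt Q .
\]
After adding independent uniform variables on $[0,h)$, the corresponding increments of $S^*$ have density $\widetilde w(x)\prod_{i<Q}\widetilde\phi_{m_i}(x_i)$. Here $\widetilde w$ is a ratio of two point probabilities, and $|\widetilde w-w|\lesssim Q^2n^{-1/2}$ by \eqref{llt}. The total variation distance between the two laws is thus $O(Q^{3/2}(Q/n)^{1/3}+Q^2n^{-1/2})=O(n^{-1/5})$.

Within each block, both paths oscillate by at most $\sqrt{n/Q}\,\log n$, except with a probability smaller than any power of $n$. For $S^*$ this holds because $\mu$ has an exponential moment and $\bP(S_n=-1)\gtrsim n^{-1/2}$. We can therefore couple $S^*$ and $b$ so that, outside an event of probability $O(n^{-1/5})$,
\begin{equation}\label{bridges}
\sup_{t\in[0,1]}\Big|\frac{S^*_{\lfloor nt\rfloor}}{\sigma\sqrt n}-b(t)\Big|\lesssim n^{-1/50}.
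\end{equation}

\noindent{\it Step 2: the metrics.}
Shift each bridge cyclically so that it starts at its first minimum. By the cycle lemma and Vervaat's theorem (see~\cite{Pit06}), $S^*$ becomes the {\L}ukasiewicz path of a tree $\cT$ with law $\bP^{(n)}$, and $b$ becomes a Brownian excursion $e$. In this way each $t\in[0,1)$ corresponds to a vertex $v(t)$ of $\cT$, and to a point of the tree coded by $e$. For a function $f$ on the circle $\R/\Z$, let
\[
d_f(s,t)=f(s)+f(t)-2\max\Big(\inf_{[s,t]}f,\ \inf_{[t,s]}f\Big),
\]
where $[s,t]$ and $[t,s]$ are the two arcs between $s$ and $t$. This expression commutes with cyclic shifts, ignores additive constants, and is Lipschitz in $f$ for the uniform norm. For $f=e$ it is the tree metric.

Marckert and Mokkadem~\cite{MM03} proved that under $\bP^{(n)}$, the {\L}ukasiewicz path and $\sigma^2/2$ times the height process differ uniformly by at most $n^{1/3}$, except with a probability smaller than any power of $n$. The graph distance $d_\cT$ between two vertices is the sum of their heights minus twice the minimum of the height process between them, up to an error of at most $2$. Since $4\lambda^2=2\sqrt n/\sigma$, it follows from \eqref{bridges} that
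\begin{equation}\label{metrics}
\bE\Big[\sup_{s,t}\Big|\frac{d_\cT(v(s),v(t))}{4\lambda^2}-d_b(s,t)\Big|\Big]\lesssim n^{-1/50}.
\end{equation}
On the exceptional events we used \eqref{tree.facts} and the Cauchy-Schwarz inequality.

\noindent{\it Step 3: the positions.}
Let $N=\lfloor n^{1/200}\rfloor$, and let $t_1,\dots,t_N$ be uniform on $[0,1)$ and independent of everything else. Condition on these times and on the two trees. Consider the vector $Y=\big((X_{v(t_i)}-X_{v(t_1)})/\lambda\big)_{i\le N}$, and the vector $Y'$ defined in the same way from $W$, without rescaling. Each of the four spatial coordinates of $Y$ has the same $N\times N$ covariance matrix $C$, and we define $C'$ likewise from $Y'$. The entries of these matrices are the same linear combinations of the two distances compared in \eqref{metrics}. Thus $\bE\|C-C'\|_{\rm op}\lesssim Nn^{-1/50}$.

The subtree spanned by the vertices $v(t_i)$ consists of at most $2N$ segments, each of length at most $2H$. A sum of $m$ simple random walk steps can be coupled with a Gaussian vector of the same covariance, with mean error $O(m^{1/3})$; see~\cite[Chapter 7]{LL10}. Doing so on each segment couples $Y$ with a Gaussian vector of the same covariance, and by \eqref{tree.facts} the mean error in each entry is $O(Nn^{1/6}/\lambda)$. Next, we realise this Gaussian vector and $Y'$ by applying $C^{1/2}$ and $(C')^{1/2}$ to the same standard Gaussian vectors. Since $\|C^{1/2}-(C')^{1/2}\|_{\rm op}^2\le\|C-C'\|_{\rm op}$, we obtain a coupling with
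\[
\max_{i\le N}\bE|Y_i-Y_i'|\lesssim Nn^{-1/12}+Nn^{-1/100}\lesssim n^{-1/200}.
\]
We complete it by sampling all remaining positions from their conditional laws.

Up to translations, $Y$ and $Y'$ are samples of $N$ independent points from $\cI_n$ and from $\cI$. By~\cite[Theorem 1]{FG15}, the mean $\mathcal W_1$-distance between a probability measure on $\R^4$ with second moment $M_2$ and the empirical measure of $N$ independent samples is $O(M_2^{1/2}N^{-1/4})$. The second moments of $\cI_n$ and $\cI$ have bounded expectations, so the triangle inequality finishes the proof.
\end{proof}

From now on we work with this coupling. For $\theta\ge0$ and $\epsilon\in(0,1]$, define
\[
\cV_\epsilon(\theta)=\frac1{\pi^2}\int_{\R^4}\Big(1-\exp\big(-\pi^2\theta\,(\cI*\psi_\epsilon)(y)\big)\Big)\,dy .
\]
Note that $0\le\cV_\epsilon(\theta)\le\theta$.

\begin{lemma}\label{lem.softvolume}
Fix $K\ge2$. There is $c>0$ such that if $j=j_{K,\rho,R}$, with $\rho=\epsilon\lambda\ge1$ and $s=\zeta(\rho/R)\le s_K$, then
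\[
\bE\Big|\frac{4\sigma^2}{\pi^2n}V_j-\cV_\epsilon\big(\Theta_K(s)\big)\Big|\lesssim\epsilon^{-1}n^{-c}.
\]
\end{lemma}

\begin{proof}[\bf Proof]
Write $\theta=\Theta_K(s)$. In the definition of $V_j$, replace $\prod_v(1-j(y-X_v))$ by $\exp(-\sum_vj(y-X_v))$. The total error is at most $n\|j\|_2^2\lesssim n\rho^{-4}$. Then replace the sum over $y$ by an integral, which costs $O(n/\rho)$ since $\psi$ is smooth. As $n=4\sigma^2\lambda^4$, we have
\[
\sum_vj(y-X_v)=\pi^2\theta\,(\cI_n*\psi_\epsilon)(y/\lambda).
\]
So, up to an error $O(1/\rho)$, the quantity $4\sigma^2V_j/(\pi^2n)$ equals $\cV_\epsilon(\theta)$ computed with $\cI_n$ in place of $\cI$. This functional of the measure is translation invariant. It is Lipschitz for $\mathcal W_1$ with constant $O(1/\epsilon)$, because $\|\psi_\epsilon(\cdot-x)-\psi_\epsilon\|_1\lesssim|x|/\epsilon$. We conclude with Lemma~\ref{lem.coupling}.
\end{proof}

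\section{Self-intersection local times}\label{sec.silt}

We now prove Proposition~\ref{prop.silt}. Throughout, $\epsilon\in(0,1/2]$, $\Lambda=\log(1/\epsilon)$, and $c_m'=(-\pi^2)^{m-1}/m!$.

\subsection{Definition and moment bounds}

Let $\Theta(s)=\sum_{k\ge1}\theta_ks^k$, regarded as a formal series. We define $\gamma_k(\epsilon)$ by the following identity between formal series in $z$:
\begin{equation}\label{formal}
\sum_{m\ge1}c'_m\,\alpha_m(\epsilon)\,\Theta\big(Z(z,\log\epsilon)\big)^m=\sum_{k\ge1}c'_k\,\gamma_k(\epsilon)\,z^k .
\end{equation}
The coefficient of $z^k$ in $\Theta(Z(z,\tau))^m$ is a polynomial in $\tau$ of degree at most $k-m$, which equals one when $k=m$. So $\gamma_k(\epsilon)$ has the form \eqref{def.gammaeps}. Since $\alpha_1(\epsilon)=1$, we have in particular
\begin{equation}\label{gamma2}
\gamma_2(\epsilon)=\alpha_2(\epsilon)-\frac2{\pi^2}(\Lambda+\theta_2).
\end{equation}

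\begin{lemma}\label{lem.moments}
For fixed integers $m,p\ge1$, one has $\|\alpha_m(\epsilon)\|_p\lesssim\Lambda^{m-1}$ and $\|\gamma_m(\epsilon)\|_p\lesssim\Lambda^{m-1}$.
\end{lemma}

\begin{proof}[\bf Proof]
The second bound follows from the first. As $\cI*\psi_\epsilon$ is a probability density, Jensen's inequality gives $\alpha_m(\epsilon)^p\le\alpha_{(m-1)p+1}(\epsilon)$. It is thus enough to treat $p=1$.

By~\cite{Ald93a}, the subtree of the tree coded by $e$ spanned by the root and $m$ uniform points is binary. For each of the finitely many possible shapes, its $2m-1$ edge lengths have a density proportional to $Le^{-2L^2}\lesssim e^{-L}$, where $L$ is their sum. Let $p_s$ be the heat kernel of $\R^4$, and let $G=\int_0^\infty e^{-s}p_s\,ds$. To each shape we attach a function, recursively: to a single leaf the function $G*\psi_\epsilon$, and to a shape whose first branch point carries two shapes with functions $F_1$ and $F_2$, the function $G*(F_1F_2)$. Then $\bE\alpha_m(\epsilon)$ is at most a constant times the sum of the integrals of these functions, over the shapes with $m$ leaves.

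Let $w(x)=(\epsilon+|x|)^{-2}(1+|x|)^{-3}$. Using $G(x)\lesssim|x|^{-2}(1+|x|)^{-10}$, and splitting the convolutions according to whether $|y|\le|x|/2$ or not, we get
\[
G*\psi_\epsilon\lesssim w,\qquad G*(w^2)\lesssim\Lambda w,\qquad\int w\lesssim1 .
\]
By induction, the function attached to a shape with $m$ leaves is $O(\Lambda^{m-1}w)$, and the lemma follows.
\end{proof}

For $K\ge2$ and small $z>0$, let
\[
\mathcal G_{K,\epsilon}(z)=\cV_\epsilon\Big(\Theta_K\big(Z(z,\log\epsilon)\big)\Big).
\]

\begin{lemma}\label{lem.taylor}
Fix $k\le K$ and $p\ge1$. If $z\Lambda$ is small enough, then
\[
\Big\|\mathcal G_{K,\epsilon}(z)-\sum_{i=1}^kc'_i\,\gamma_i(\epsilon)\,z^i\Big\|_p\lesssim z^{k+1}\Lambda^k .
\]
\end{lemma}

\begin{proof}[\bf Proof]
Let $\theta=\Theta_K(Z(z,\log\epsilon))$, so that $0\le\theta\lesssim z$. Taylor's formula for the exponential gives
\[
\Big|\cV_\epsilon(\theta)-\sum_{m=1}^kc'_m\,\alpha_m(\epsilon)\,\theta^m\Big|\lesssim z^{k+1}\alpha_{k+1}(\epsilon).
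\]
As a function of $z$, $\theta^m$ is analytic and $O(\Lambda^{-m})$ on the disc of radius $c_1/(1+\Lambda)$. By Cauchy's estimates, it differs from its Taylor polynomial of degree $k$ by $O(z^{k+1}\Lambda^{k+1-m})$. This polynomial is unchanged if $\Theta_K$ is replaced by $\Theta$, since $k\le K$. The result now follows from \eqref{formal} and Lemma~\ref{lem.moments}.
\end{proof}

\subsection{Convergence}

Fix $k\ge1$, and let $K=7(k+1)$. Let $\epsilon/2\le\epsilon'\le\epsilon$, and let $z>0$ be such that $z\Lambda$ is small. For large $n$, choose $R$ so that $\zeta(\lambda/R)=z$, and consider the obstacles
\[
j=j_{K,\epsilon\lambda,R},\qquad j'=j_{K,\epsilon'\lambda,R}.
\]
Their parameters $s$ in \eqref{def.soft} are $Z(z,\log\epsilon)$ and $Z(z,\log\epsilon')$, which are at most $2z$. Let $\rho=\epsilon\lambda$. By Lemma~\ref{lem.soft}, both $2\sigma^2u_j$ and $2\sigma^2u_{j'}$ are within $O(\rho^{-2}(z^{K+1}+\rho^{-2}))$ of $U_{K,R}$ on $\partial_\rho$. We apply Proposition~\ref{prop.comp} and Lemma~\ref{lem.softvolume}, and let $n\to\infty$. This gives
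\begin{equation}\label{two.scales}
\bE\big|\mathcal G_{K,\epsilon}(z)-\mathcal G_{K,\epsilon'}(z)\big|\lesssim\big(\epsilon^2+z^{K+1}\big)^{1/7}\lesssim\epsilon^{2/7}+z^{k+1}.
\end{equation}
By Lemma~\ref{lem.taylor}, the random polynomial $\Pi(z)=\sum_{i=1}^kc'_i\big(\gamma_i(\epsilon)-\gamma_i(\epsilon')\big)z^i$ therefore satisfies
\[
\bE|\Pi(z)|\lesssim\epsilon^{2/7}+z^{k+1}\Lambda^k .
\]
For small $\epsilon$ we may use this at $z=z_0,2z_0,\dots,kz_0$, where $z_0=\epsilon^{2/(7(k+1))}$. Since $\Pi(0)=0$ and
\[
\sum_{i=0}^k(-1)^{k-i}\binom ki\,\Pi(iz_0)=k!\,c'_k\,z_0^k\,\big(\gamma_k(\epsilon)-\gamma_k(\epsilon')\big),
\]
we deduce that $\bE|\gamma_k(\epsilon)-\gamma_k(\epsilon')|\lesssim z_0\Lambda^k$. The inequality $\bE|Y|^p\le(\bE|Y|)^{1/2}(\bE|Y|^{2p-1})^{1/2}$ and Lemma~\ref{lem.moments} then give $\|\gamma_k(\epsilon)-\gamma_k(\epsilon')\|_p\lesssim\epsilon^c$ for some $c=c(k,p)>0$. Summing over dyadic scales proves the convergence stated in Proposition~\ref{prop.silt}. The same argument, with $\epsilon'=\epsilon$ and with $j'$ built from another function $\psi$, shows that the limit does not depend on $\psi$. \hfill$\square$

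\subsection{The double intersection local time is not Gaussian}

We use Aldous' decomposition~\cite[Theorem 2]{Ald94}. Cut $e$ at the level of its minimum between two independent uniform times. This produces the two sub-excursions above this level that contain the uniform times, and a third excursion obtained by concatenating what is left. Their durations $(\Delta_1,\Delta_2,\Delta_3)$ have the Dirichlet$(\frac12,\frac12,\frac12)$ distribution. After Brownian rescaling, they become independent standard excursions $e_1,e_2,e_3$, independent of the durations.

Accordingly, $\cI$ is the sum of three measures. The $i$-th one is a translate of a copy of ISE built on $e_i$, with mass multiplied by $\Delta_i$ and space dilated by $\Delta_i^{1/4}$. The first two are rooted at the same point. Let $\gamma_2^{(i)}(\cdot)$ refer to the $i$-th copy. Expanding the square in $\alpha_2(\epsilon)$ and using \eqref{gamma2}, we get
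\[
\gamma_2(\epsilon)=\sum_{i=1}^3\Delta_i\,\gamma_2^{(i)}\big(\epsilon\Delta_i^{-1/4}\big)+\frac1{2\pi^2}\sum_{i=1}^3\Delta_i\log\Delta_i+Y_\epsilon ,
\]
where $Y_\epsilon$ is the sum of the cross terms, all of which are nonnegative. On the event $E=\{\min_i\Delta_i\ge1/4\}$, every other term converges in $L^1$, and so $Y_\epsilon$ converges in $L^1$ to some $Y$. If $|\gamma_2|$ had exponential moments of all orders, then by H\"older's inequality $\bE[e^{tY};E]$ would be finite for all $t$.

Let $\mathcal F$ be the $\sigma$-field generated by the $\Delta_i$ and the $e_i$. Keeping only the cross term between the first two pieces, Fatou's lemma gives, on $E$,
\[
\bE[Y\mid\mathcal F]\ge2\Delta_1\Delta_2\int_0^1\!\!\int_0^1\frac{ds\,ds'}{(2\pi)^2\big(\sqrt{\Delta_1}\,e_1(s)+\sqrt{\Delta_2}\,e_2(s')\big)^2}\ge\frac{c}{(\max e_1+\max e_2)^2}.
\]
The explicit law of the maximum of $e$~\cite{Ken76} shows that $\bP(\max e\le h)\ge e^{-C/h^2}$ for small $h$. By Jensen's inequality,
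\[
\bE[e^{tY};E]\ge\bP(E)\exp\Big(\frac{ct}{4h^2}-\frac{2C}{h^2}\Big).
\]
For large $t$ the right-hand side tends to infinity as $h\to0$. This contradiction completes the proof of Proposition~\ref{prop.silt}. \hfill$\square$

\section{Volume of the sausage}\label{sec.main}

It remains to put the previous sections together.

\begin{proof}[\bf Proof of Theorem~\ref{thm.main}]
We use the coupling of Lemma~\ref{lem.coupling}, which does not depend on $A$, $K$ or $p$. Fix these three parameters, with $p$ an integer. We may assume that $n$ is large. Let $R=\BCap(A)$ and $z=z_n\asymp1/\log n$. Let $K'>K$ and $\beta$ be large constants, and set
\[
\epsilon=(\log n)^{-\beta},\qquad\rho=\epsilon\lambda,\qquad j=j_{K',\rho,R}.
\]
Then $A\subset B(\rho)$, and $\zeta(\rho/R)=Z(z,\log\epsilon)\le2z$.

By Theorem~\ref{thm.hit} and Lemma~\ref{lem.soft}, both $2\sigma^2u_A$ and $2\sigma^2u_j$ are within $O(\rho^{-2}z^{K'+1})$ of $U_{K',R}$ on $\partial_\rho$. Proposition~\ref{prop.comp} and Lemma~\ref{lem.softvolume} then give
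\[
\bE\Big|\frac{4\sigma^2}{\pi^2n}|\cR+A|-\mathcal G_{K',\epsilon}(z)\Big|\lesssim\big(z^{K'+1}+\epsilon^2\big)^{1/7}+\epsilon^{-1}n^{-c}.
\]
The random variable on the left is bounded by a constant, so its $L^p$ norm is at most a constant times the $p$-th root of its mean. If $K'$ and $\beta$ are large enough, this norm is $O(z^{K+1})$.

Next, $\Lambda=\log(1/\epsilon)\asymp\log\log n$. Lemma~\ref{lem.taylor}, with $k=K+1$, and Lemma~\ref{lem.moments} show that
\[
\Big\|\mathcal G_{K',\epsilon}(z)-\sum_{k=1}^{K+1}c'_k\,\gamma_k(\epsilon)\,z^k\Big\|_p\lesssim z^{K+2}\Lambda^{K+1}\lesssim z^{K+1}.
\]
Finally, by Proposition~\ref{prop.silt}, if $\beta$ is large enough then $\|\gamma_k(\epsilon)-\gamma_k\|_p\lesssim z^{K+1}$ for all $k\le K+1$. Since $\gamma_{K+1}\in L^p$, the term of index $K+1$ can be absorbed in the error, and \eqref{main.exp} follows.
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cor.main}]
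From \eqref{def.zeta} and the value of $\lambda_n$,
\[
z_n=\frac4{\log n}+\frac{4\big(4\log\log n+4\log\BCap(A)+\log(\sigma^2/64)+o(1)\big)}{(\log n)^2}.
\]
Theorem~\ref{thm.main} with $K=2$ thus gives
\[
|\cR+A|=\frac{\pi^2n}{\sigma^2}\Big(\frac1{\log n}+\frac{4\log\log n+4\log\BCap(A)+\log(\sigma^2/64)-2\pi^2\gamma_2+o(1)}{(\log n)^2}\Big),
\]
where $o(1)$ tends to zero in every $L^p$, and $\gamma_2$ is the same for all sets $A$. The three statements follow at once.
\end{proof}

\section{Open problems}\label{sec.open}

We end with three questions left open by this work.

\paragraph{Logarithmic capacity.}
When $d\ge5$, the branching capacity is comparable to the capacity associated with the kernel $(1+|x-y|)^{4-d}$, see~\cite{ASS26}. In dimension four the natural kernel is $-\log(1+|x-y|)$. How close is $-\log\BCap(A)$ to the minimal logarithmic energy of a probability measure on $A$, uniformly in $A$? Our estimates do not answer this, since their constants depend on $A$.

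\paragraph{The laws of the local times.}
Proposition~\ref{prop.silt} shows that $\gamma_2$ has some infinite exponential moment. We expect it to have a finite one as well, and it would be interesting to identify the critical exponent. The growth of $\|\gamma_k\|_p$ with $k$, which decides whether the series in \eqref{main.exp} can be resummed, is also unknown.

\paragraph{Dimension five.}
There we expect fluctuations of order $n^{3/4}$, governed again by a double self-intersection local time. Lemma~\ref{lem.second} is too crude to reach this precision, because it exploits the cancellation in only one of the two factors $D_y$ and $D_{y'}$.

\begin{thebibliography}{AOSS25}

\bibitem[ADJ13]{ADJ13} L. Addario-Berry, L. Devroye, S.~Janson. Sub-Gaussian tail bounds for the width and height of conditioned Galton--Watson trees. Ann. Probab. 41 (2013), 1072--1087.

\bibitem[Ald93a]{Ald93a} D. Aldous. The continuum random tree III. Ann. Probab. 21 (1993), 248--289.

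\bibitem[Ald93b]{Ald93b} D. Aldous. Tree-based models for random distribution of mass. J. Statist. Phys. 73 (1993), 625--641.

\bibitem[Ald94]{Ald94} D. Aldous. Recursive self-similarity for random trees, random triangulations and Brownian excursion. Ann. Probab. 22 (1994), 527--545.

\bibitem[AOSS25]{AOSS25} A. Asselah, I. Okada, B. Schapira, P. Sousi. Branching random walks and Minkowski sum of random walks. Probab. Theory Related Fields 191 (2025), 1289--1322.

\bibitem[ASS26]{ASS26} A. Asselah, B. Schapira, P. Sousi. Local times and capacity for transient branching random walks. Probab. Theory Related Fields 194 (2026), 1443--1493.

\bibitem[BH25]{BH25} T. Bai, Y. Hu. A central limit theorem for the range of random walk indexed by an infinite tree. arXiv:2511.17101.

\bibitem[BR05]{BR05} R. F. Bass, J. Rosen. An almost sure invariance principle for the range of planar random walks. Ann. Probab. 33 (2005), 1856--1885.

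\bibitem[BHJ23]{BHJ23} N. Berestycki, T. Hutchcroft, A. Jego. Thick points of 4D critical branching Brownian motion. arXiv:2312.00711.

\bibitem[Del99]{Del99} J.-F. Delmas. Some properties of the range of super-Brownian motion. Probab. Theory Related Fields 114 (1999), 505--547.

\bibitem[Dyn88a]{Dyn88a} E. B. Dynkin. Self-intersection gauge for random walks and for Brownian motion. Ann. Probab. 16 (1988), 1--57.

\bibitem[Dyn88b]{Dyn88b} E. B. Dynkin. Representation for functionals of superprocesses by multiple stochastic integrals, with applications to self-intersection local times. Ast\'erisque 157--158 (1988), 147--171.

\bibitem[Dys57]{Dys57} F. J. Dyson. Ground-state energy of a hard-sphere gas. Phys. Rev. 106 (1957), 20--26.

\bibitem[FG15]{FG15} N. Fournier, A. Guillin. On the rate of convergence in Wasserstein distance of the empirical measure. Probab. Theory Related Fields 162 (2015), 707--738.

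\bibitem[Ken76]{Ken76} D. P. Kennedy. The distribution of the maximum Brownian excursion. J. Appl. Probab. 13 (1976), 371--376.

\bibitem[LL10]{LL10} G. F. Lawler, V. Limic. Random walk: a modern introduction. Cambridge University Press, 2010.

\bibitem[LG86]{LG86} J.-F. Le Gall. Propri\'et\'es d'intersection des marches al\'eatoires. I. Convergence vers le temps local d'intersection. Comm. Math. Phys. 104 (1986), 471--507.

\bibitem[LG90]{LG90} J.-F. Le Gall. Wiener sausage and self-intersection local times. J. Funct. Anal. 88 (1990), 299--341.

\bibitem[LGL15]{LGL15} J.-F. Le Gall, S. Lin. The range of tree-indexed random walk in low dimensions. Ann. Probab. 43 (2015), 2701--2728.

\bibitem[LGL16]{LGL16} J.-F. Le Gall, S. Lin. The range of tree-indexed random walk. J. Inst. Math. Jussieu 15 (2016), 271--317.

\bibitem[MM03]{MM03} J.-F. Marckert, A. Mokkadem. The depth first processes of Galton--Watson trees converge to the same Brownian excursion. Ann. Probab. 31 (2003), 1655--1678.

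\bibitem[Pet75]{Pet75} V. V. Petrov. Sums of independent random variables. Springer, 1975.

\bibitem[Pit06]{Pit06} J. Pitman. Combinatorial stochastic processes. Lecture Notes in Math. 1875, Springer, 2006.

\bibitem[Ros92]{Ros92} J. Rosen. Renormalization and limit theorems for self-intersections of superprocesses. Ann. Probab. 20 (1992), 1341--1368.

\bibitem[Sp64]{Sp64} F. Spitzer. Electrostatic capacity, heat flow, and Brownian motion. Z. Wahrscheinlichkeitstheorie und Verw. Gebiete 3 (1964), 110--121.

\bibitem[Zhu16]{Zhu16} Q. Zhu. On the critical branching random walk I: branching capacity and visiting probability. arXiv:1611.10324.

\bibitem[Zhu21]{Zhu21} Q. Zhu. On the critical branching random walk III: the critical dimension. Ann. Inst. Henri Poincar\'e Probab. Stat. 57 (2021), 73--93. arXiv:1701.08917.

\end{thebibliography}
\end{document}
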